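# The Zaks–Perles–Wills conjecture and the largest maximal lattice-free polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ and $k\ge1$ we determine the largest volume of a $d$-dimensional lattice polytope with $k$ interior lattice points, and show that only the Zaks–Perles–Wills simplex attains it. Together with the known three-dimensional case, this proves the Zaks–Perles–Wills conjecture. We also determine the unique largest maximal lattice-free lattice polytope, proving a conjecture of Averkov. Both results extend to rational polytopes of any fixed precision.

## 1. Introduction

A *lattice polytope* in $\mathbb R^d$ is a full-dimensional polytope with vertices in $\mathbb Z^d$. We write $\operatorname{vol}$ for Lebesgue measure and $\operatorname{Vol}=d!\operatorname{vol}$ for normalized volume. A *$j$-dimensional projection* of a polytope is its image under a linear map $\pi:\mathbb R^d\to\mathbb R^j$ with $\pi(\mathbb Z^d)=\mathbb Z^j$.

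Fix an integer $s\ge1$. A polytope is *$s$-hollow* if its interior misses $s\mathbb Z^d$. An $s$-hollow lattice polytope is *maximal* if it is not properly contained in another one. Counting points of $s\mathbb Z^d$ in lattice polytopes is equivalent to counting integer points in polytopes with vertices in $\frac1s\mathbb Z^d$.

Put
$$t_0=s,\qquad t_{i+1}=t_i(t_i+1).$$
For $s=1$ this sequence is $1,2,6,42,1806,\dots$, and the numbers $t_i+1$ form Sylvester's sequence. By induction,
$$\prod_{i=0}^{m-1}(t_i+1)=\frac{t_m}{s},\qquad \sum_{i=0}^{m-1}\frac{s}{t_i+1}=1-\frac{s}{t_m}.\tag{1}$$
For $k\ge0$ consider the simplex
$$S^{(s)}_{d,k}=\operatorname{conv}\bigl(0,\ (t_0+1)e_1,\dots,(t_{d-2}+1)e_{d-1},\ (k+1)t_{d-1}e_d\bigr).$$
It was introduced by Zaks, Perles and Wills [22] for $s=1$ and by Lagarias and Ziegler [15] for general $s$. The case $k=0$ appears in [6, Remark 3.10].

By (1), its normalized volume is $(k+1)t_{d-1}^2/s$, and its interior points in $s\mathbb Z^d$ are exactly the points $s(1,\dots,1,i)$ with $1\le i\le k$. For $k=0$ it is maximal $s$-hollow. Indeed, with $\mathbf 1=(1,\dots,1)$, each facet has one of the points $s\mathbf 1$, $s(\mathbf 1-e_i)$ in its relative interior.

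### Previous results

**Polytopes with interior lattice points.** Let $s=1$ and $k\ge1$. Scott [20] found the sharp area bound in the plane. The *Zaks–Perles–Wills conjecture* goes back to [22, 12, 15] and is stated explicitly in [7]. It says that for $d\ge3$ the simplex $S^{(1)}_{d,k}$ has the largest volume among lattice polytopes with $k$ interior lattice points, and is the unique maximizer unless $(d,k)=(3,1)$.

Hensley [12] proved that the volume is bounded. After improvements by Lagarias and Ziegler [15] and Pikhurko [19], the best bound for general $d$ and $k$ was
$$\operatorname{vol}P\le k\,\bigl(d(2d+1)t_{2d}\bigr)^d,$$
due to Averkov, Krümpelmann and Nill [4]. For fixed $k$ its logarithm has order $d4^d$, whereas the conjectured order is $2^d$. For simplices, [4] gives $\operatorname{Vol}P\le(d+1)k\,t_{d-1}^2$.

The conjecture was known in the following cases:

- simplices with $k=1$ [3];
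- simplices with a facet containing exactly one lattice point in its relative interior [2];
- reflexive polytopes [8];
- dimension three, by Kasprzyk [14] for $k=1$, Balletti and Kasprzyk [7] for $k=2$, and very recently Liu, Tang, Tao and Zhang [16] for $k\ge3$.

In the plane, sharp bounds for rational polygons are due to Bohnert [10].

**Lattice-free polytopes.** Motivated by cutting plane theory, Averkov, Wagner and Weismantel [6] proved that there are finitely many maximal $s$-hollow lattice polytopes up to equivalence. They placed the largest volume between $(s+1)^{\Omega(2^d)}$ and $(s+1)^{O(d4^d)}$. Nill and Ziegler [18] proved an upper bound of the same form for all $s$-hollow lattice polytopes with no $s$-hollow $(d-1)$-dimensional projection.

Averkov [2] conjectured that $S^{(1)}_{d,0}$ is the unique largest maximal $1$-hollow lattice polytope. This was known for $d\le3$ by classification [6, 5].

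### New results

**Theorem 1.** *Let $d\ge2$ and $s\ge1$ satisfy $t_{d-2}\ge6$. This holds for all $s$ if $d\ge4$, and for all $s\ge2$ if $d=3$. Let $P\subset\mathbb R^d$ be a lattice polytope and let $k=|\operatorname{int}P\cap s\mathbb Z^d|$. If $k=0$, assume that $P$ has no $s$-hollow $(d-1)$-dimensional projection. Then*
$$\operatorname{Vol}P\le\frac{(k+1)\,t_{d-1}^2}{s}.$$
*Equality holds if and only if $P=US^{(s)}_{d,k}+v$ for some $U\in \mathrm{GL}_d(\mathbb Z)$ and $v\in s\mathbb Z^d$.*

If an $s$-hollow lattice polytope $P$ has an $s$-hollow projection along a lattice vector $v\ne0$, then $P+[0,v]$ is a larger $s$-hollow lattice polytope. So Theorem 1 applies to every maximal $s$-hollow lattice polytope, and gives the sharp form of the volume bounds in [6] and [18]. Combining the case $s=1$ with the cited results for $d\le 3$, which we do not reprove, gives the following.

**Corollary 2.** *The Zaks–Perles–Wills conjecture holds for all $d\ge3$ and $k\ge1$. Averkov's conjecture holds in every dimension.*

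### Method

We project $P$ onto a polytope $Q$ of the largest dimension $j<d$ for which $\operatorname{Vol}Q\le t_j/s$, with one small adjustment to this condition. Integrality of $Q$ gives a sharp comparison between $P$ and its fiber over an interior lattice point of $Q$ (Section 2). By maximality of $j$, all proper projections of this fiber have large volume. A theorem about polytopes with arbitrary real vertices (Section 3) shows that such a fiber contains many interior lattice points.

The use of projections and fibers in this subject goes back to [13, 6, 18]. We also use a reduced basis in the style of Kannan and Lovász [13], and Blaschke shaking as applied to lattice point problems by Freyer and Lucas [11]. The summation by parts in Sections 3.4 and 5 is a form of Soundararajan's argument on unit fractions [21], also used in [3].

Besides Minkowski's convex body theorem and the Brunn–Minkowski inequality, the proof of Theorem 1 uses two classical results. Write $\mathbb E_Qf$ for the mean of $f$ over $Q$.

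- **Berwald's inequality** [9]. If $f\ge0$ is concave on a convex body $Q\subset\mathbb R^j$ and $i\ge1$ is an integer, then $\binom{j+i}{i}\mathbb E_Q(f^i)\le\bigl((j+1)\mathbb E_Qf\bigr)^i$.
- **Mahler's planar inequality** [17]. An origin-symmetric convex body $D\subset\mathbb R^2$ and its polar $D^\circ$ satisfy $\operatorname{vol}D\cdot\operatorname{vol}D^\circ\ge8$.

## 2. Comparing a polytope with one fiber

Let $Q\subset\mathbb R^j$ be a full-dimensional polytope. Call $x\in\operatorname{int}Q$ *$N$-central* if
$$(j+1)\,\mathbb E_Qf\le Nf(x)\quad\text{for every concave }f:Q\to[0,\infty).\tag{2}$$
For $j=0$ we regard the single point as interior and $1$-central, and set $\operatorname{Vol}Q=1$.

**Lemma 3.** *Let $Q\subset\mathbb R^j$ be a lattice polytope with $j\ge1$. Every $x\in\operatorname{int}Q\cap\mathbb Z^j$ is $N$-central for $N=\operatorname{Vol}Q$.*

*Suppose that equality holds in (2) for this $N$ and a continuous $f\not\equiv0$. Then $f$ is affine and $Q$ is a simplex. Moreover, for each vertex $v$ with $f(v)>0$, the other vertices together with $x$ form an affine basis of $\mathbb Z^j$.*

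*Proof.* For a facet $F$, let $g_F\ge0$ be the affine function on $Q$ measuring lattice distance from $F$. Let $\operatorname{Vol}F\in\mathbb Z_{>0}$ be the normalized volume of $F$ relative to the lattice in its affine hull. We claim that
$$(j+1)\,\mathbb E_Qg_F\le H:=\operatorname{Vol}Q/\operatorname{Vol}F,\tag{3}$$
with equality only if $Q$ is a pyramid over $F$.

This is clear for $j=1$. For $j\ge2$, choose unimodular affine coordinates in which $g_F$ is a coordinate. Let $\varphi(r)$ be the volume of the section of $Q$ at height $r\ge0$, and let $h=\max_Qg_F$. Since $Q$ contains a pyramid over $F$ of height $h$, we have $h\le H$.

The function $\psi(r)=\varphi(0)(1-r/H)_+^{j-1}$ has the same integral over $[0,\infty)$ as $\varphi$. On $[0,h]$, the difference $\varphi^{1/(j-1)}-\psi^{1/(j-1)}$ is concave and vanishes at $0$. Beyond $h$ we have $\varphi=0$. Hence there is an $r_0$ such that $(r-r_0)(\varphi(r)-\psi(r))\le0$ for all $r\geq 0$. Integrating gives $\int r\varphi\le\int r\psi$, which is (3). Equality forces $\varphi=\psi$ almost everywhere. Then $h=H$, so $Q$ equals the pyramid it contains.

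Now let $g\ge f$ be affine with $g(x)=f(x)$. By Farkas' lemma, $g=\sum_F\alpha_Fg_F$ with $\alpha_F\ge0$. Since $g_F(x)\ge1$ and $\operatorname{Vol}F\ge1$,
$$(j+1)\mathbb E_Qf\le\sum_F\alpha_F\frac{\operatorname{Vol}Q}{\operatorname{Vol}F}\le\operatorname{Vol}Q\sum_F\alpha_Fg_F(x)=\operatorname{Vol}Q\cdot f(x).$$
In the case of equality, $f=g$. Also, whenever $\alpha_F>0$, the facet $F$ is a unimodular simplex, $g_F(x)=1$, and $Q$ is a pyramid over $F$. This gives the remaining assertions. ∎

**Lemma 4.** *Let $R\subset\mathbb R^j\times\mathbb R^i$ be a full-dimensional polytope, where $i\ge1$. Let $Q$ be its image in $\mathbb R^j$, and let $R_y\subset\mathbb R^i$ be its fiber over $y$. If $x$ is $N$-central in $Q$, then*
$$\operatorname{Vol}R\le N^i\operatorname{Vol}Q\cdot\operatorname{Vol}R_x.$$

*Proof.* The case $j=0$ is trivial. Otherwise $f(y)=(\operatorname{vol}R_y)^{1/i}$ is concave by Brunn–Minkowski. Berwald's inequality and (2) give
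$$\operatorname{Vol}R=i!\operatorname{Vol}Q\binom{j+i}{i}\mathbb E_Q(f^i)\le i!\operatorname{Vol}Q\,\bigl(Nf(x)\bigr)^i.\qquad∎$$

## 3. Polytopes whose projections are large

In this section vertices may be arbitrary real points. The *covering radius* $\mu(R)$ of a full-dimensional polytope $R\subset\mathbb R^i$ is the least $\mu$ with $\mu R+\mathbb Z^i=\mathbb R^i$.

Fix an integer $t\ge1$ and put
$$u_0=t,\qquad u_{i+1}=u_i(u_i+1),\qquad c_i=\frac{u_{i-1}+1}{t},\qquad \tau_i=c_1\cdots c_i=\frac{u_i}{t^{i+1}}.$$
As in (1), $\sum_{i=1}^m1/c_i=1-t/u_m$.

**Theorem 5.** *Let $p\ge2$ and $u_{p-2}\ge6$. Let $K\subset\mathbb R^p$ be a full-dimensional polytope with at most $k$ interior points in $\mathbb Z^p$, where $k\ge0$. Assume:*

**(H1)** *For $1\le i<p$, every $i$-dimensional projection of $K$ has normalized volume greater than $\tau_i$.*

**(H2)** *If $t=1$, then every one-dimensional projection of $K$ has length at least $3$, and every three-dimensional projection $R$ satisfies $\operatorname{Vol}R\ge43$ and $\mu(R)\ge1-\operatorname{Vol}R/441$.*

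*Then $\operatorname{Vol}K<(k+1)u_{p-1}^2/t^{p+1}$.*

The proof occupies this section. Suppose, for a contradiction, that
$$\operatorname{Vol}K\ge(k+1)u_{p-1}^2/t^{p+1}.\tag{4}$$

### 3.1. Choice of coordinates

Let $K_i$ be the projection of $K$ onto the first $i$ coordinates. Put
$$V_i=\operatorname{Vol}K_i,\qquad \ell_i=\max\{\lambda:\lambda v\in K_i-K_i\text{ for some }v\in\mathbb Z^i\setminus\{0\}\}.$$
The maximum is attained at a primitive vector. We choose the lattice basis so that it is attained at $v=e_i$ for every $i$. To arrange this, treat $i=p,p-1,\dots,1$ in turn, at each step changing only the first $i$ coordinates.

Let $F$ be a fiber of $K_i\to K_h$. Two distinct interior points of $F/\ell_i\subset\mathbb R^{i-h}$ cannot differ by an integer vector. Hence $\operatorname{vol}F\le\ell_i^{i-h}$, and
$$\operatorname{vol}K_i\le\ell_i^{\,i-h}\operatorname{vol}K_h\qquad(0\le h<i\le p).\tag{5}$$

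### 3.2. Shaking

The *shaking* $\operatorname{Sh}_i$ of a polytope slides each chord parallel to $e_i$ along its line until its lower end lies in $\{x_i=0\}$. The result is a polytope of the same volume. Its projection onto any set of coordinates omitting $i$ is unchanged.

Shaking does not increase the number of interior lattice points. Indeed, an open interval of length $a>0$ contains at least $\lceil a\rceil-1$ integers, and $(0,a)$ contains exactly that many.

After applying $\operatorname{Sh}_i$, the polytope is *down-closed in direction $i$*: it lies in $\{x_i\ge0\}$ and is stable under decreasing $x_i$ towards $0$. Shaking in another direction preserves this property. Therefore
$$\Delta=\operatorname{Sh}_1\operatorname{Sh}_2\cdots\operatorname{Sh}_pK$$
is down-closed in every direction and has at most $k$ interior lattice points. For $I\subset[p]=\{1,\dots,p\}$, put $\Delta_I=\Delta\cap\mathbb R^I$. This is also the coordinate projection of $\Delta$ onto $\mathbb R^I$.

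**Lemma 6.**

(a) *$\Delta_{[i]}=\operatorname{Sh}_1\cdots\operatorname{Sh}_iK_i$. In particular, $\operatorname{Vol}\Delta_{[i]}=V_i$.*

(b) *$\Delta_{\{i\}}=[0,\ell_i]$.*

(c) *For $i\ge2$, the polygon $\Delta_{\{i-1,i\}}$ has area at most $\ell_i^2$. In particular, $\ell_{i-1}\le2\ell_i$.*

*Proof.* (a) The polytope $\operatorname{Sh}_{i+1}\cdots\operatorname{Sh}_pK$ projects onto $K_i$ and is down-closed in the last $p-i$ directions. So its intersection with $\mathbb R^{[i]}$ is $K_i$. The remaining shakings commute with taking this intersection.

(b) The projection of $\operatorname{Sh}_iK_i$ onto the $i$th axis is $[0,\ell_i]$, and the remaining shakings do not change it.

(c) Let $C=\frac12(K_i-K_i)\cap\mathbb R^{\{i-1,i\}}$. The symmetric polygon $2C/\ell_i$ has no nonzero interior lattice point. Minkowski's theorem gives $\operatorname{vol}C\le\ell_i^2$.

Let $(\alpha,\eta)\in\Delta_{\{i-1,i\}}$. By (a), this point lies in $\operatorname{Sh}_{i-1}\operatorname{Sh}_iF$ for some fiber $F$ of $K_i\to K_{i-2}$. Thus $F$ contains two segments of length $\eta$, parallel to $e_i$, whose $(i-1)$st coordinates differ by $\alpha$. Their convex hull $\Pi$ is a possibly degenerate parallelogram. So $\frac12(\Pi-\Pi)\subset C$ is a translate of $\Pi$, and $(\alpha,\eta)\in\operatorname{Sh}_{i-1}\operatorname{Sh}_iC$. This proves the area bound. Finally, $\Delta_{\{i-1,i\}}$ contains a triangle of area $\ell_{i-1}\ell_i/2$. ∎

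### 3.3. Half-spaces containing $\Delta$

Hypothesis (H1) controls $\Delta_I$ directly only when $I$ is an initial segment. The next proposition supplies what we need for arbitrary $I$.

**Proposition 7.** *Let $b\in\mathbb R_{\ge0}^p$ satisfy $\langle b,x\rangle\le1$ on $\Delta$. Then*
$$\prod_{h\in I}b_h<\frac1{\tau_{|I|}}\qquad\text{for every nonempty }I\subsetneq[p].$$

*Proof.* Let $I$ be an inclusion-minimal counterexample. Put $m=|I|$ and $i=\max I$. For $h\in I$ let $a_h=1/b_h$, and let $X=\prod_{h\in I}a_h\le\tau_m$. By Lemma 6(b) and minimality,
$$\ell_h\le a_h\le c_m\quad(h\in I),\qquad\text{with }a_h<c_m\text{ if }m\ge2.\tag{6}$$
If $i=m$, then $V_m=\operatorname{Vol}\Delta_{[m]}\le X\le\tau_m$, contrary to (H1). So $i>m$.

By (H1) and (4), we have $V_i\ge\tau_{i-1}u_{i-1}/t$, strictly if $i<p$. Hence
$$V_i\ge\tau_m\,c_m^{\,i-m}\,G(m,i),\qquad G(m,i):=\prod_{h=m}^{i-1}\frac{u_h}{u_{m-1}+1},\tag{7}$$
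again strictly if $i<p$.

**Step 1: $i=m+1$.** Write $I=[m+1]\setminus\{h-1\}$ with $2\le h\le m+1$. Let $w(\eta)$ be the length of the section of $\Delta_{\{h-1,h\}}$ at $x_h=\eta$. For a point of $\Delta_{[m+1]}$ with $x_h=\eta$, the coordinates indexed by $I\setminus\{h\}$ satisfy $\sum_r x_r/a_r\le1-\eta/a_h$. Therefore
$$\operatorname{vol}\Delta_{[m+1]}\le\frac{X}{a_h(m-1)!}\int_0^{\ell_h}w(\eta)\Bigl(1-\frac{\eta}{a_h}\Bigr)^{m-1}d\eta.$$

Choose $w_0(\eta)=\kappa(\ell_h-\eta)$ with the same integral over $[0,\ell_h]$ as $w$. Lemma 6(c) gives $\kappa\le2$. The function $w-w_0$ is concave and is nonnegative at $\ell_h$. So it is nonpositive up to some point and nonnegative afterwards. Its integral against a nonincreasing function is therefore nonpositive. It follows that the displayed integral is at most
$$\int_0^{a_h}2(a_h-\eta)\Bigl(1-\frac\eta{a_h}\Bigr)^{m-1}d\eta=\frac{2a_h^2}{m+1}.$$
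We obtain
$$V_{m+1}\le2mXa_h.\tag{8}$$

Since $G(m,m+1)=u_{m-1}$, inequalities (6)–(8) give $u_{m-1}\le2m$, strictly unless $(m,p)=(1,2)$. That case is impossible, because $p=2$ implies $u_0\ge6$. So $u_{m-1}<2m$, which forces $t=1$ and $m\le2$.

**Step 2: $i\ge m+2$.** Apply (5) between consecutive elements of $\{0\}\cup I$ and use (6). This gives
$$V_i\le i!\,X\,c_m^{\,i-m}.\tag{9}$$
By (7), $G(m,i)\le i!$. We show that this forces $(t,m,i)=(1,1,3)$.

With $y=u_{m-1}$ we have $G(m,m+2)=y^2(y^2+y+1)$. If $m\le2$ and $(t,m)\ne(1,1)$, then $y\ge2$ and $G(m,m+2)\ge28>(m+2)!$. For $m\ge2$, increasing $m$ by one multiplies $G(m,m+2)$ by at least $(y+1)^2\ge m+3$. Thus $G(m,m+2)>(m+2)!$ whenever $(t,m)\ne(1,1)$. For $(t,m)=(1,1)$ we have $G(1,4)=63>4!$.

Finally, increasing $i\ge3$ by one multiplies $G(m,i)$ by at least $u_{i-1}\ge i+1$. This proves the assertion.

**Step 3: the remaining sets.** We now know that $t=1$, so $(c_1,c_2)=(2,3)$ and $(\tau_1,\tau_2)=(2,6)$. We also know that
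$$I\in\bigl\{\{2\},\{3\},\{1,3\},\{2,3\}\bigr\}.$$

If $I=\{1,3\}$, then (6) gives $\ell_1<3$, contrary to (H2).

Let $D=K_2-K_2$. Neither $D/\ell_2$ nor $3D^\circ$ has a nonzero interior lattice point, the latter by (H2). The theorems of Mahler and Minkowski give
$$8\le\operatorname{vol}D\cdot\operatorname{vol}D^\circ\le4\ell_2^2\cdot\tfrac49.$$
So $\ell_2>2$, which excludes $I=\{2\}$.

For the last two sets we use the covering radius. For a polytope $A\subset\mathbb R^3$, let $\nu(A)$ be the measure of its image in $\mathbb R^3/\mathbb Z^3$. If $\nu(A)>\frac12$, then the images of $A$ and $x-A$ meet for every $x$, so $2A+\mathbb Z^3=\mathbb R^3$. Thus
$$\nu(K_3/\lambda)>\tfrac12\quad\Longrightarrow\quad\mu(K_3)\le2/\lambda.\tag{10}$$

If $I=\{3\}$, then $V_3\le48$ by (9). If $I=\{2,3\}$, then $V_3\le24a_2<72$ by (8). In both cases (H2) gives $\mu(K_3)\ge41/49$.

Suppose $\ell_3\le17/7$. Then the interior of $\frac7{17}K_3$ maps injectively to the torus, and its volume is at least $\frac{43}6(\frac7{17})^3>\frac12$. By (10), $\mu(K_3)\le14/17<41/49$, a contradiction. Hence $a_3\ge\ell_3>17/7$. This forces
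$$I=\{2,3\},\qquad 2<a:=a_2<42/17.$$
In particular $V_3\le24a<63$, so (H2) gives $\mu(K_3)>6/7$.

We contradict this by applying (10) with $\lambda=7/3$. Put $\rho=\max(\lambda,a)\ge\ell_2$. Let $f(y)$ be the length of the fiber of $K_3$ over $y\in K_2$. Translate so that $f$ is maximal at $0$; this does not affect $\nu$. By concavity, the fiber of $K_3/\lambda$ over $y/\rho$ has length $f(\lambda y/\rho)/\lambda\ge f(y)/\lambda$. The interior of $K_2/\rho$ maps injectively to $\mathbb R^2/\mathbb Z^2$. Therefore
$$\nu(K_3/\lambda)\ge\frac1{\rho^2}\int_{K_2}\min\Bigl(1,\frac f\lambda\Bigr)\ge\frac1{\lambda\rho^2}\Bigl(\frac{43}6-\int_{K_2}(f-\lambda)_+\Bigr).$$

By Lemma 6(a), the last integral is the volume of $\Delta_{[3]}\cap\{x_3\ge\lambda\}$. On this set we have $0\le x_1\le\ell_1\le2\ell_2<5$. Since $a_3\le6/a$, we also have $x_2/a+ax_3/6\le1$. So $(x_2,x_3)$ lies in a triangle of area $3(1-7a/18)^2$, and the integral is at most $15(1-7a/18)^2$.

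It follows that $\nu(K_3/\lambda)>\frac12$ provided that
$$\frac76\max\Bigl(\frac73,a\Bigr)^2+15\Bigl(1-\frac{7a}{18}\Bigr)^2<\frac{43}6.$$
The left side is convex in $a$. Its values at $a=2$ and $a=42/17$ are
$$\frac{343}{54}+\frac{20}{27}<7.10\qquad\text{and}\qquad\frac{2058}{289}+\frac{20}{867}<7.15,$$
while $43/6>7.16$. Hence $\mu(K_3)\le6/7$, a contradiction. ∎

### 3.4. Proof of Theorem 5

We choose a point $z\ge\mathbf 1$, a vector $b\ge0$ and an integer $q\in[p]$ such that $\langle b,x\rangle\le\langle b,z\rangle=1$ for all $x\in\Delta$.

*Case A: $\mathbf 1\notin\operatorname{int}\Delta$.* Take $z=\mathbf 1$ and $q=1$, and obtain $b$ from a separating hyperplane. Since $\Delta$ is down-closed, any negative entries of the normal vector may be replaced by zero before normalizing.

*Case B: $\mathbf 1\in\operatorname{int}\Delta$.* Let $z$ maximize $\sum_i\log z_i$ on $\Delta\cap\{z\ge\mathbf 1\}$. Let $q\ge1$ be the number of indices with $z_i>1$. The first-order optimality condition gives an outer normal $\xi$ of $\Delta$ at $z$ with $\xi_i\ge1/z_i$ for all $i$, and with equality when $z_i>1$. Put $b=\xi/\langle\xi,z\rangle$.

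In both cases $\beta_i=b_iz_i$ defines a probability vector. Reorder the entries of $\beta$ so that
$$\beta_1\ge\dots\ge\beta_m\ge\beta_{m+1}=\dots=\beta_p,\qquad m=p-q,$$
with the first $m$ entries coming from coordinates where $z_i=1$. By Proposition 7,
$$\beta_1\cdots\beta_i<1/\tau_i\qquad(1\le i\le m).\tag{11}$$

Put $Z=z_1\cdots z_p$. We claim that
$$Z\le2^{q-1}(k+1).\tag{12}$$
This is trivial in Case A. In Case B put $n_i=\lceil z_i\rceil-1\geq 1$ for the $q$ indices with $z_i>1$. Consider the integer points whose $i$th coordinate lies in $[1,n_i]$ for these indices and equals $1$ otherwise. For small $\varepsilon>0$, each is coordinatewise at most the interior point $(1-\varepsilon)z+\varepsilon\mathbf 1$, and so is interior to $\Delta$. Hence $\prod n_i\le k$. Repeated use of $(n+1)(n'+1)\le2(nn'+1)$, valid for $n,n'\ge1$, gives
$$Z\le\prod(n_i+1)\le2^{q-1}\Bigl(\prod n_i+1\Bigr)\le2^{q-1}(k+1).\tag{13}$$

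Next compare $\beta$ with the probability vector
$$\gamma=\Bigl(\frac1{c_1},\dots,\frac1{c_m},\frac{t}{qu_m},\dots,\frac{t}{qu_m}\Bigr).$$
Let $r$ be the number of positive entries of $\beta$. For $i\le r$ put $E_i=\sum_{h\le i}\log(\beta_h/\gamma_h)$. By (11), $E_i<0$ whenever $i\le m$. The inequality $\log y\ge1-1/y$ and summation by parts give
$$0\le\sum_{i\le r}\beta_i\log\frac{\beta_i}{\gamma_i}=\sum_{i<r}(\beta_i-\beta_{i+1})E_i+\beta_rE_r,$$
with equality on the left only if $\beta=\gamma$.

If $r<p$, then $r\le m$ and the right side is negative. So $r=p$. Each term $(\beta_i-\beta_{i+1})E_i$ is nonpositive, because the first factor vanishes for $i>m$. Hence $E_p\ge0$, strictly if $m\ge1$.

Since $\Delta\subset\{x\ge0:\langle b,x\rangle\le1\}$, we conclude using (12) that
$$\operatorname{Vol}K\le\frac{Z}{\prod\beta_i}\le\frac{Z}{\prod\gamma_i}\le(k+1)\,\frac{2^{q-1}q^q\,u_{p-q}^{\,q+1}}{t^{p+1}}.\tag{14}$$
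If $q=1$, then $m\ge1$ and the middle inequality is strict. This contradicts (4).

For $q\ge2$ put $y=u_{p-q}$. Then (14) contradicts (4) as soon as
$$2^{q-1}q^q<\Gamma_q(y):=\frac{u_{p-1}^2}{y^{q+1}}=\prod_{h=p-q}^{p-2}\Bigl(\frac{(u_h+1)^2}{u_h}\cdot\frac{u_h}{y}\Bigr).$$
Viewed through the recursion as a function of $y\ge1$, the product is increasing. We check the possible values of $q$.

- If $q=2$, then $y\ge6$ and $\Gamma_2(6)=49/6>8$.
- If $q=3$, then $y\ge2$ and $\Gamma_3(2)=441/4>108$.
- If $q=4$ and $y\ge2$, then $\Gamma_4(2)=903^2/8>2048$.
- If $q\ge5$, start from $\Gamma_5(1)=1806^2>50000$. Induction applies because $\Gamma_{q+1}(1)>\Gamma_q(1)^2$ and $2^q(q+1)^{q+1}<(2^{q-1}q^q)^2$.

Only the case $t=1$, $p=q=4$ remains. Here
$$\Delta\subset\Sigma:=\Bigl\{x\ge0:\sum_i\frac{x_i}{4z_i}\le1\Bigr\},\qquad 1764(k+1)\le\operatorname{Vol}\Delta\le\operatorname{Vol}\Sigma=256Z.$$
Put $\omega=441/512$. Together with (13), these inequalities give
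$$Z\ge8\omega(k+1),\qquad z_i\ge\omega(n_i+1)>\tfrac53,\qquad\operatorname{Vol}\Delta\ge\omega\operatorname{Vol}\Sigma.\tag{15}$$

Relabel the coordinates so that $n_1\le\dots\le n_4$. The polytope $\Delta$ misses the corner $\Sigma\cap\{x_4>\ell_4\}$, so
$$\Bigl(1-\frac{\ell_4}{4z_4}\Bigr)^4\le1-\omega<\Bigl(\frac58\Bigr)^4.$$
Thus $\ell_4>\frac32z_4$. The point $\frac35z+\frac25\ell_4e_4\in\Delta$ therefore exceeds $(1,1,1,\frac65z_4)$ in every coordinate. So $(1,1,1,\eta)\in\operatorname{int}\Delta$ for $0<\eta\le\frac65z_4$. In particular, $k+1>\frac65z_4$.

If $n_3=1$, then $Z\le8z_4<\frac{20}3(k+1)$.

If $n_3\ge2$, put $A=n_1n_2$ and $B=n_3n_4$. By (15), $\frac65z_4>n_4+1$. So $(1,1,1,n_4+1)$ is an interior lattice point not yet counted, and $k\ge AB+1$. Using $(n_3-2)(n_4-2)\ge0$ and $(A-1)(B-2)\ge0$, we get
$$Z\le2(A+1)\cdot\tfrac32(B+2)\le6(AB+2)\le6(k+1).$$

Both conclusions contradict (15), since $8\omega>6.8$. This proves Theorem 5. ∎

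## 4. The inequality in Theorem 1

Put $T_j=t_j/s$. The hypotheses imply that every projection of $P$ of dimension $j\le d-1$ is a lattice polytope with an interior point in $s\mathbb Z^j$. Call such a projection $Q$ *small* if one of the following holds.

- **(A)** $\operatorname{Vol}Q\le T_j$.
- **(B)** Some $x\in\operatorname{int}Q\cap s\mathbb Z^j$ is $N$-central with $N\le T_j$ and $N\operatorname{Vol}Q<T_j^2$.

In case (A), take any $x\in\operatorname{int}Q\cap s\mathbb Z^j$ and put $N=\operatorname{Vol}Q$. By Lemma 3, in both cases $x$ is $N$-central and
$$N^i\operatorname{Vol}Q\le T_j^{\,i+1}\qquad(i\ge1).\tag{16}$$

The zero-dimensional projection is small. Choose a small projection $Q$ of the largest possible dimension $j\le d-1$, and put $p=d-j$. After a linear unimodular change of coordinates, $Q$ is the projection of $P\subset\mathbb R^j\times\mathbb R^p$ onto the first factor. Let $K=\frac1sP_x$. Since $x$ is interior to $Q$, the polytope $K$ is full-dimensional and has at most $k$ interior points in $\mathbb Z^p$. Lemma 4 and (16) give
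$$\operatorname{Vol}P\le T_j^{\,p+1}s^p\operatorname{Vol}K=\frac{t_j^{\,p+1}}{s}\operatorname{Vol}K.\tag{17}$$

If $p=1$, then $K$ is an interval of length at most $k+1$, and (17) gives the required bound.

Suppose $p\ge2$. We apply Theorem 5 with $t=t_j$. Then $u_i=t_{j+i}$ and $u_{p-2}=t_{d-2}\ge6$.

*Verification of (H1).* Let $\pi K$ be an $i$-dimensional projection of $K$ with $1\le i<p$. Then $R=(\mathrm{id}\times\pi)P$ is a projection of $P$ of dimension $j+i\le d-1$. It is not small, so $\operatorname{Vol}R>T_{j+i}$. Its fiber over $x$ is $s\,\pi K$. By Lemma 4 and (16),
$$\operatorname{Vol}(\pi K)>\frac{T_{j+i}}{s^iT_j^{\,i+1}}=\frac{t_{j+i}}{t_j^{\,i+1}}=\tau_i.$$

*Verification of (H2).* If $t=1$, then $s=1$, $j=0$, $K=P$ and $d\ge4$. Normalized volumes of lattice polytopes are integers, so (H1) gives the lower bounds $3$ and $43$.

Suppose that a three-dimensional projection $R$ has $\mu:=\mu(R)<1-\operatorname{Vol}R/441$. Let $c$ be its centroid. The translate $(1-\mu)c+\mu R$ of $\mu R$ contains a lattice point $x'$, which is interior to $R$. For concave $f\ge0$ on $R$, concavity and Jensen's inequality give
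$$f(x')\ge(1-\mu)f(c)\ge(1-\mu)\mathbb E_Rf.$$
So $x'$ is $N'$-central with
$$N'=\frac4{1-\mu}<\frac{42^2}{\operatorname{Vol}R}<42.$$
Since $T_3=42$, the projection $R$ satisfies (B). This contradicts the maximality of $j=0$.

Theorem 5 and (17) now give the strict inequality $\operatorname{Vol}P<(k+1)t_{d-1}^2/s$ whenever $p\ge2$. ∎

## 5. The equality case

We need the following version of the unit fraction lemma of [21]; compare [3].

**Lemma 8.** *Let $\beta_1\ge\dots\ge\beta_r>0$ satisfy*
$$\beta_1\cdots\beta_m\le s^m(1-\beta_1-\dots-\beta_m)\qquad(1\le m\le r).$$
*Then $1-\beta_1-\dots-\beta_r\ge s/t_r$, with equality only if $\beta_i=s/(t_{i-1}+1)$ for all $i$.*

*Proof.* We use induction on $r$, the case $r=0$ being trivial. Put $\gamma_i=s/(t_{i-1}+1)$ and $D_m=\sum_{i\le m}(\gamma_i-\beta_i)$. By (1) and induction, $D_m\ge0$ for $m<r$. It suffices to show that $D_r\le0$ implies $\beta=\gamma$.

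If $D_r\le0$, then $\prod\beta_i\le s^{r+1}/t_r=\prod\gamma_i$. Hence
$$0\le\sum_i\log\frac{\gamma_i}{\beta_i}\le\sum_i\frac{\gamma_i-\beta_i}{\beta_i}=\sum_{m<r}D_m\Bigl(\frac1{\beta_m}-\frac1{\beta_{m+1}}\Bigr)+\frac{D_r}{\beta_r}\le0.$$
Equality in $\log y\le y-1$ forces $\beta=\gamma$. ∎

We saw in Section 1 that $S^{(s)}_{d,k}$ satisfies the hypotheses of Theorem 1 and attains the bound. Conversely, suppose that $P$ attains the bound. In Section 4 we must then have $p=1$. Put $n=d-1$, and let $f(y)$ be the length of the fiber $P_y$. Equality holds throughout
$$\operatorname{Vol}P=\operatorname{Vol}Q\cdot(n+1)\mathbb E_Qf\le N\operatorname{Vol}Q\cdot f(x)\le T_n^2\,s(k+1).$$
Thus we are in case (A), with $\operatorname{Vol}Q=T_n$ and $f(x)=s(k+1)$, and equality holds in Lemma 3.

So $Q$ is a simplex $\operatorname{conv}(v_0,\dots,v_n)$ and $f$ is affine. Let $\beta_0,\dots,\beta_n$ be the barycentric coordinates of $x$, and let $J=\{i:f(v_i)>0\}\ne\emptyset$. By Lemma 3, $\beta_i=1/\operatorname{Vol}Q=s/t_n$ for $i\in J$.

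**The barycentric coordinates.** We claim that every nonempty $I\subset\{0,\dots,n\}\setminus J$ satisfies
$$\prod_{i\in I}\beta_i\le s^{|I|}\Bigl(1-\sum_{i\in I}\beta_i\Bigr).\tag{18}$$
The argument is the one behind the product–sum inequalities of [1]; see also [15, 19].

For $m\in\mathbb R^I$ put $M=\sum_{i\in I}m_i$ and $\delta_i=s(M\beta_i-m_i)$. The absolute determinant of the linear map $m\mapsto\delta$ is the right side of (18). If (18) fails, Minkowski's theorem gives a nonzero $m\in\mathbb Z^I$ with $|\delta_i|<\beta_i$ for all $i\in I$. Here $M\ne0$, since otherwise $|m_i|<1$ for all $i$. Changing sign, assume $M>0$.

The point
$$x'=x+s\sum_{i\in I}m_i(x-v_i)\in s\mathbb Z^n$$
has barycentric coordinates $\beta_i+\delta_i>0$ for $i\in I$ and $(1+sM)\beta_i$ for $i\notin I$. So $x'$ is interior to $Q$, and $f(x')=(1+sM)f(x)>s(k+1)$. The fiber over $x'$ then contains at least $k+1$ points of $\operatorname{int}P\cap s\mathbb Z^d$. This contradiction proves (18).

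Apply Lemma 8 to the $r=n+1-|J|$ coordinates outside $J$. It gives $|J|s/t_n\ge s/t_r$. If $|J|\ge2$, then $r\le n-1$ and
$$|J|\ge t_n/t_{n-1}=t_{d-2}+1>d.$$
The last inequality holds because $t_{d-2}\ge6$, and $t_i\ge i+2$ for $i\ge2$. But $Q$ has only $d$ vertices. So $|J|=1$, and equality holds in Lemma 8. After relabeling,
$$J=\{0\},\qquad\beta_0=\frac{s}{t_n},\qquad\beta_i=\frac{s}{t_{i-1}+1}\quad(1\le i\le n).$$

**The projection.** These are also the barycentric coordinates of $s\mathbf 1$ in the simplex $Q^*$ with vertices $v_0^*=0$ and $v_i^*=(t_{i-1}+1)e_i$. Since $\beta_0\operatorname{Vol}Q^*=1$, the points $s\mathbf 1,v_1^*,\dots,v_n^*$ form an affine basis of $\mathbb Z^n$. By Lemma 3, so do $x,v_1,\dots,v_n$.

The affine unimodular map taking the latter basis to the former sends $v_0$ to $v_0^*$. It preserves $s\mathbb Z^n$, because it sends $x$ to $s\mathbf 1$. We may therefore assume $Q=Q^*$ and $x=s\mathbf 1$.

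**The fibers.** Write
$$P=\{(y,\zeta):y\in Q,\ g(y)\le\zeta\le g(y)+f(y)\}.$$
Here $g$ is convex, $g+f$ is concave and $f$ is affine, so $g$ is affine. The points $(v_i,g(v_i))$ are vertices of $P$, so $g(v_i)\in\mathbb Z$. The open interval $\bigl(g(x),g(x)+s(k+1)\bigr)$ contains at most $k$ multiples of $s$, so $g(x)\in s\mathbb Z$.

Since $x,v_1,\dots,v_n$ is an affine lattice basis, $g$ maps $\mathbb Z^n$ into $\mathbb Z$ and $s\mathbb Z^n$ into $s\mathbb Z$. The shear $(y,\zeta)\mapsto(y,\zeta-g(y))$ therefore preserves both $\mathbb Z^d$ and $s\mathbb Z^d$. Finally, $f$ vanishes at $v_1,\dots,v_n$, and $f(0)=f(x)/\beta_0=(k+1)t_{d-1}$. So the shear maps $P$ onto $S^{(s)}_{d,k}$. This completes the proof of Theorem 1. ∎
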